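\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bC{{\mathbb C}}\def\bR{{\mathbb R}}\def\bZ{{\mathbb Z}}
\def\mL{{\mathcal L}}\def\la{\langle}\def\ra{\rangle}
\def\eps{\varepsilon}\def\bn{{\mathbf n}}\def\be{{\mathbf e}}

\begin{document}

\noindent{\LARGE\bf Triviality of the photon in four-dimensional\\[1mm] scalar electrodynamics}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\small{\bf Abstract}.
Four-dimensional electrodynamics is expected to lose its interaction when the ultraviolet cutoff is removed. We prove this for the photon of non-compact lattice scalar electrodynamics, with no smallness assumption on the couplings. Fix any bare charge and any quartic coupling, and tune the bare mass in any way from the symmetric side. Then the field strength converges to a free Maxwell field, possibly of zero charge, and it becomes independent of the Higgs density. In particular, either the renormalized charge or the renormalized vacuum polarization vanishes. The proof separates a finite-dimensional topological sector, made of constant fluxes, from the dynamical one. Correlation inequalities define the charge on the former, and reflection positivity forces the same charge on the latter.}

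\section{Introduction}

Whether electrodynamics survives the removal of its cutoff is one of the oldest questions in quantum field theory. Landau and Pomeranchuk argued that vacuum polarization screens a point charge completely, so that no interaction is left in the continuum \cite{LP}. Their argument takes perturbation theory beyond its range, and it does not exclude an interacting limit at a finite bare charge, a possibility raised in \cite{GML}. For the neutral $\varphi^4$ field, triviality is a theorem in dimensions above four \cite{Aiz,Fro} and in dimension four \cite{ADC}. We know of no comparable theorem for a gauge field coupled to charged matter.

Scalar electrodynamics on the lattice is the natural test case. Its correlation inequalities go back to \cite{BFS}, and it has both a Coulomb and a Higgs regime \cite{KK,BN}. The renormalized charge of lattice electrodynamics was bounded in \cite{Lus}, and numerical evidence for triviality is reported in \cite{Baig}. The scaling limits in the literature concern other situations. Gross \cite{Gro} and Driver \cite{Dri} consider compact gauge fields without matter, the latter on the current sector only. Chatterjee \cite{Cha} obtains a Proca field deep in the Higgs regime, with the bare charge tending to zero. None of these results reaches a critical point of the interacting model, which is where a continuum theory would have to be found.

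In this paper we determine the continuum limit of the photon field at every point of the phase diagram, critical or not, when that point is approached from the symmetric side. The limit exists without passing to subsequences, and it is a free Maxwell field whose charge $q_R\geq0$ is given by a susceptibility. It also decouples from the density $|\phi|^2$ of the matter field. This is Theorem \ref{thmMain}. It excludes the scenario of \cite{GML} for these limits. The theorem does not cover a jump of $q_R$ approached from its lower side, nor the field divided by a vanishing charge. Remark \ref{remScope} states precisely what is left open.

Our strategy has a parallel in the work of Benini, Capoferri and Dappiaggi on free Abelian gauge fields \cite{BCD}. They split the observables orthogonally into a dynamical sector and finite-dimensional topological sectors, and they build a state one sector at a time. On the dynamical sector they use the ground state of an ultra-static spacetime with compact Cauchy surface. We use their names for two analogous sectors of the interacting lattice theory. The topological sector consists of the six constant fluxes, and its fluctuations bound all others from above. Ground states on cylinders with finite cross-section then show that the dynamical sector attains this bound. Abelian duality is used at the end, to control large bare charges.

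Several tools have other sources. We use Ginibre's duplication \cite{Gin}, together with a Cauchy--Schwarz argument that Regev and Stephens-Davidowitz found for lattice Gaussians \cite{RS}. Subadditivity in free boxes is the familiar device of homogenization theory \cite{AKM}. Reflection positivity in diagonal planes is due to \cite{FILS}. Spectral consequences of reflection positivity are central to \cite{ADC} and to recent Gaussian limits for planar height functions \cite{DKLM,OAI}. Finally, a Wightman field with a free two-point function is known to be free \cite{FJ}. That result suggests ours, but it assumes the existence, the covariance and the two-point function of the limit, all of which must be proved here.

\medskip
The paper is organized as follows. Section \ref{secPre} defines the model and derives the correlation inequalities. Section \ref{secDec} studies the two sectors and proves that they carry the same charge. Section \ref{secLim} constructs the limit state and shows that it factorizes. It ends with the example of large bare charge.

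\section{Preliminaries}\label{secPre}

This section fixes the notation and collects the inequalities used later. The letter $C$ denotes constants whose value may change from line to line.

\subsection{Lattice forms}

We regard $\bZ^4$ as a cubical complex. Its coboundary is $d$, the adjoint of $d$ for the $\ell^2$ product $(\cdot,\cdot)$ is $\delta$, and $\|dA\|^2\leq16\|A\|^2$. The centre of a cell $c$ is $x_c$. A constant form $v\in\Lambda^k=\Lambda^k\bC^4$ has a value $v(c)$ on each oriented $k$-cell, and it defines the plane waves
\[
f_{\xi,v}(c)=e^{i\xi\cdot x_c}\,v(c),\qquad \xi\in\bR^4 .
\]
With $\hat\xi_j=2\sin(\xi_j/2)$, the cochain $\delta f_{\xi,v}$ is the plane wave with polarization $-i\,\iota_{\hat\xi}v$.

For $\xi\neq0$ let $P(\xi)$ be the orthogonal projection of $\Lambda^2$ onto $\xi\wedge\Lambda^1$. Its kernel is $\iota_\xi\Lambda^3$, and
\begin{equation}\label{eqP}
|P(\xi)v|^2=|v|^2-|\xi\wedge v|^2/|\xi|^2 .
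\end{equation}
Write $\Omega^k_c$ for the smooth compactly supported real $k$-forms on $\bR^4$. The Fourier multiplier $P$ with symbol $P(\xi)$ projects $L^2$ onto the closure of $d\Omega^1_c$, and $1-P$ projects onto the closure of $\delta\Omega^3_c$.

For $f\in\Omega^2_c$ we put $f_\eps(c)=\eps^2f(\eps x_c)(c)$, so that $\|f_\eps\|\to\|f\|$ as $\eps\to0$. For $a\in\Omega^1_c$ we put $a^\eps(c)=\eps\,a(\eps x_c)(c)$, and we define $h^\eps$ in the same way for $h\in\Omega^3_c$. Taylor's formula gives
\begin{equation}\label{eqDisc}
\|da^\eps-(da)_\eps\|\to0,\qquad \|\delta h^\eps-(\delta h)_\eps\|\to0 .
\end{equation}

A \emph{box} is a set $X=\{x\in\bZ^4: a_i\leq y_i\leq b_i,\ i=1,\dots,4\}$ with integers $a_i<b_i$. Here either $y=x$, or $y$ arises from $x$ by replacing one pair $(x_1,x_j)$ with $(x_1-x_j,x_1+x_j)$. The numbers $b_i-a_i$ are its sides, and $|X|$ is its number of sites. The edges and plaquettes with all vertices in $X$ form the sets $X_1$ and $X_2$. The resulting complex is connected and simply connected. Indeed, it comes from a product of intervals with a connected planar complex that contains every square enclosed by one of its cycles.

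\subsection{Configurations}

A configuration on a box $X$ is a real $1$-cochain $A$ together with a field $\phi:X\to\bC$. The bare couplings are
\[
g=(q,\mu,\lambda)\in(0,\infty)\times\bR\times(0,\infty).
\]
With $F=dA$, the action with free boundary conditions is
\begin{equation}\label{eqAction}
S_X=\frac1{2q^2}\sum_{c\in X_2}F_c^2-\sum_{xy\in X_1}\mathrm{Re}\big(\bar\phi_x e^{iA_{xy}}\phi_y\big)+\sum_{x\in X}\big(\mu|\phi_x|^2+\lambda|\phi_x|^4\big).
\end{equation}
The diagonal part of the kinetic term has been absorbed into the mass parameter $\mu$. The symmetric phase lies on the side of large $\mu$.

We fix the gauge by setting $A=0$ on a spanning tree. Since $X$ is simply connected, $d$ is injective on the remaining variables, so $\exp(-S_X)$ is integrable. The normalized expectation is denoted by $\la\cdot\ra_X$. A change of tree is a gauge transformation with constant Jacobian, hence it does not affect gauge invariant observables.

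\subsection{Observables}

For a $2$-cochain $f$ let $F(f)=\sum_{c\in X_2}F_cf(c)$, and set
\[
\mL_X(f)=\la\exp F(f)\ra_X\quad(f\text{ real}),\qquad Q_X(f)=\la|F(f)|^2\ra_X\quad(f\text{ complex}).
\]
In the next lemma the couplings may vary in space. We replace $q^{-2}$ by $\beta_c>0$, multiply the hopping term of the edge $b$ by $t_b\geq0$, and allow $\mu_x$ and $\lambda_x$ to depend on $x$.

\begin{lemma}\label{lemGin}
The quantity $\mL_X(f)$ is non-increasing in each $\beta_c$ and $t_b$, and non-decreasing in each $\mu_x$ and $\lambda_x$. Moreover $\log\mL_X(f)\geq\frac12Q_X(f)$.
\end{lemma}

\begin{proof}
Write $\phi_x=r_xe^{i\alpha_x}$. The pair $\psi=(A,\alpha)$ ranges over the product $G$ of a vector space and a torus. Both $F_c$ and $\theta_{xy}=A_{xy}+\alpha_y-\alpha_x$ are homomorphisms on $G$. The measure is invariant under $\psi\mapsto-\psi$, so $\mL_X(f)=\la\cosh F(f)\ra_X$.

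Take two independent copies $(\psi,r)$ and $(\psi',r')$, and substitute $\psi=u-v$, $\psi'=u+v$. This is a surjective endomorphism of $G\times G$ with finite kernel, so it preserves Haar measure up to a constant. Let $\mathcal C$ be the cone generated by the functions
\[
K(u)K(v)\prod_x(r_x+r_x')^{a_x}(r_x-r_x')^{b_x},\qquad a_x,b_x\in\bZ_{\geq0},
\]
with $K$ real, continuous and of at most exponential growth. It is closed under products. It contains $r_xr_y\pm r'_xr'_y$, $r_x^2-r_x'^2$ and $r_x^4-r_x'^4$. For $b=xy$ it also contains
\begin{align*}
r_xr_y\cos\theta_b(\psi)\pm r'_xr'_y\cos\theta_b(\psi')={}&(r_xr_y\pm r'_xr'_y)\cos\theta_b(u)\cos\theta_b(v)\\
&+(r_xr_y\mp r'_xr'_y)\sin\theta_b(u)\sin\theta_b(v).
\end{align*}

Every element of $\mathcal C$ has non-negative expectation in the doubled measure. To see this, expand the exponential of the hopping terms, whose exponent lies in $\mathcal C$. The quartic potential justifies termwise integration. The Gaussian weight has the form $K(u)K(v)$, so the integral of each term over $(u,v)$ is a square. The integral over $(r_x,r_x')$ vanishes by symmetry if $b_x$ is odd, and it is non-negative otherwise.

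Let $O$ be one of $-F_c^2$, $r_xr_y\cos\theta_{xy}$, $r_x^2$, $r_x^4$. Then $O(\psi,r)-O(\psi',r')\in\mathcal C$, the first case being $4F_c(u)F_c(v)$. With $\ell=F(f)$ we also have
\[
\cosh\ell(\psi)-\cosh\ell(\psi')=-2\sinh\ell(u)\sinh\ell(v).
\]
Hence the covariance of $\cosh F(f)$ and $O$ is non-positive. Differentiating $\mL_X(f)$ in the couplings gives the monotonicity.

The doubled expectation $B(K,K')$ of $K(u)K'(v)$ is a non-negative symmetric bilinear form. For $K=\exp(2\ell)$ one finds $B(K,1)=\mL_X(f)^2$ and $B(K,K)=\mL_X(2f)$, while $B(1,1)=1$. The Cauchy--Schwarz inequality gives $\mL_X(2f)\geq\mL_X(f)^4$. Therefore $\log\mL_X(f)\geq4^k\log\mL_X(2^{-k}f)$, and the right side tends to $\frac12Q_X(f)$.
\end{proof}

\begin{proposition}\label{prpBracket}
For every box $X$,
\begin{equation}\label{eqBare}
\tfrac12Q_X(f)\leq\log\mL_X(f)\leq\tfrac12q^2\|f\|^2 .
\end{equation}
If $Y^1,\dots,Y^N\subseteq X$ are disjoint boxes and $f_i$ is supported in $Y^i_2$, then
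\begin{equation}\label{eqSub}
\mL_X\Big(\sum_if_i\Big)\leq\prod_i\mL_{Y^i}(f_i),\qquad Q_X\Big(\sum_if_i\Big)\leq\sum_iQ_{Y^i}(f_i).
\end{equation}
\end{proposition}

\begin{proof}
The lower bound in \eqref{eqBare} is part of Lemma \ref{lemGin}. For the upper bound set all $t_b=0$. This increases $\mL_X$ and makes $F$ a Gaussian field with covariance at most $q^2$.

For \eqref{eqSub} choose a spanning tree of $X$ that contains one of each $Y^i$. On the cells that belong to no $Y^i$, set $t_b=0$ and lower $\beta_c$ to $\eta>0$. Again $\mL_X$ increases. Integrating out the variables outside the $Y^i$ leaves the product measure, multiplied by a constant and by $\exp(-\eta E)$. Here $E$ is a non-negative quadratic form independent of $\eta$. Let $\eta\to0$. The inequality for $Q$ follows by expanding to second order in $f$, separately for the real and imaginary parts.
\end{proof}

By \eqref{eqSub}, for finitely supported $f$ the quantities $\mL_X(f)$ and $Q_X(f)$ decrease to limits $\mL_g(f)$ and $Q_g(f)$ as $X$ exhausts $\bZ^4$. Thus the law of $F$ converges, with all exponential moments. The limit is invariant under the lattice symmetries and satisfies \eqref{eqBare} and \eqref{eqSub}.

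The moduli $r_x=|\phi_x|$ are tight as well. Conditionally on all other variables, $r_x$ has density proportional to $r\exp(sr-\mu r^2-\lambda r^4)$ with $|s|\leq\sum_{y\sim x}r_y$. The conditional expectation of $\exp(r_x^2)$ is therefore at most $C\exp(C|s|^{4/3})\leq C'\exp(\frac1{16}\sum_{y\sim x}r_y^2)$. By H\"older's inequality, $M=\max_x\la\exp(r_x^2)\ra_X$ satisfies $M\leq C'M^{1/2}$. We fix a limit point of the joint law of $(F,r)$ along the cubes $[-L,L]^4$ and denote it by $\la\cdot\ra_g$.

\medskip
The field strength at lattice spacing $\eps$ is the random distribution
\[
F_\eps(f)=F(f_\eps),\qquad f\in\Omega^2_c .
\]
This is the Riemann sum that pairs $f$ with the curvature $\eps^{-2}F$. Its normalization is the physical one, since gauge invariance ties $A$ to the phase of a field of unit charge. The \emph{free Maxwell field of charge $q_R$} is the centred Gaussian distribution whose value on $f$ has variance $q_R^2\|Pf\|^2$.

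\section{Orthogonal decomposition}\label{secDec}

At momentum $\xi\neq0$, the polarizations split orthogonally into exact and coexact ones. The Bianchi identity kills the latter, and the former make up the dynamical sector. At $\xi=0$ there remain the six harmonic forms, which make up the topological sector. We first introduce a covariance that is defined at every momentum, including zero. We then compare its values on the two sectors.

\subsection{Topological sector}

We write $\Gamma[v]$ for the value of a Hermitian form $\Gamma$ on $v$, and we identify forms with matrices. For the cube $B=\{1,\dots,L\}^4$ let $\Gamma_{g,L}(\xi)[v]=Q_B(f_{\xi,v})/|B|$. This form is continuous in $(g,\xi)$.

\begin{proposition}\label{prpGamma}
For every $\xi\in\bR^4$ and $v\in\Lambda^2$ the limit $\Gamma_g(\xi)[v]=\lim Q_X(f_{\xi,v})/|X|$ exists as all sides of the box $X$ tend to infinity. It has the following properties.
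\begin{enumerate}
\item $0\leq\Gamma_g(\xi)\leq\Gamma_{g,L}(\xi)+Cq^2L^{-1/2}$, with $C$ universal.
\item $\Gamma_g(0)$ is a multiple of the identity. If $\hat\xi\neq0$, then $\Gamma_g(\xi)$ vanishes on $\ker P(\hat\xi)$.
\item If $f$ is finitely supported and $\hat f(\xi)\in\Lambda^2$ is its Fourier transform, taken with respect to the centres of the plaquettes, then
\begin{equation}\label{eqParseval}
Q_g(f)=\int_{[-\pi,\pi]^4}\Gamma_g(\xi)[\hat f(\xi)]\,\frac{d\xi}{(2\pi)^4}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a box $Y$ with all sides at least $L-1$. A much larger box $X$ contains disjoint lattice translates of $Y$ which cover all but a fraction $C/L$ of $X_2$. A translation multiplies $f_{\xi,v}$ by a phase. Apply \eqref{eqSub} on the covered plaquettes, \eqref{eqBare} on the others, and the triangle inequality for $Q_X^{1/2}$. This gives
\[
\limsup_X\frac{Q_X(f_{\xi,v})}{|X|}\leq\frac{Q_Y(f_{\xi,v})}{|Y|}+Cq^2|v|^2L^{-1/2}.
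\]
The existence of the limit and property 1 follow.

Coordinate reflections and permutations preserve $\Gamma_{g,L}(0)$. The former make it diagonal and the latter make it scalar. If $P(\hat\xi)v=0$, then $f_{\xi,v}$ is the codifferential of a bounded $3$-cochain. Since $dF=0$, the variable $F(f_{\xi,v})$ in the cube $B$ equals $F(f')$ for a bounded $f'$ supported near the boundary. Hence $Q_B(f_{\xi,v})=O(L^3)$. This proves property 2.

The translate of $f$ by $y\in\bZ^4$ is $f^y=\int e^{-i\xi\cdot y}f_{\xi,\hat f(\xi)}\,d\xi/(2\pi)^4$. Parseval's identity gives
\[
\frac1{|B|}\sum_yQ_B(f^y)=\int\Gamma_{g,L}(\xi)[\hat f(\xi)]\,\frac{d\xi}{(2\pi)^4}.
\]
When the support of $f^y$ lies deep inside $B$, the term $Q_B(f^y)$ is close to $Q_g(f)$. The other non-zero terms are bounded, and there are $O(L^3)$ of them. Letting $L\to\infty$ and using dominated convergence on the right proves \eqref{eqParseval}.
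\end{proof}

We define the \emph{renormalized charge} $q_R(g)\in[0,q]$ by
\begin{equation}
\Gamma_g(0)=q_R(g)^2\,\mathrm{id}.
\end{equation}
By Lemma \ref{lemGin} it is non-decreasing in each of $q$, $\mu$ and $\lambda$. By property 1 it is upper semicontinuous. More generally, if $g_\eps\to g$ and $\xi\neq0$, properties 1 and 2 give
\begin{equation}\label{eqCeiling}
\limsup_{\eps\to0}\Gamma_{g_\eps}(\eps\xi)[v]\leq q_R(g)^2\,|P(\xi)v|^2 .
\end{equation}
Indeed, we may replace $v$ by $P(\widehat{\eps\xi})v$, which tends to $P(\xi)v$. We then let $\eps\to0$ and $L\to\infty$, in this order.

\subsection{Dynamical sector}

We next study $\Gamma_g$ along lines. The admissible directions, with their time functions $\tau$ and periods $\ell$, are
\[
\bn=\be_1,\quad\tau=x_1,\quad\ell=2;\qquad\qquad
\bn=\frac{\be_1-\be_j}{\sqrt2},\quad\tau=x_1-x_j,\quad\ell=\sqrt2 .
\]
For $l\in\bZ$, the reflection $R_l$ in the hyperplane $\tau=l$ is a lattice symmetry. The translation by $\ell\bn$ raises $\tau$ by $2$.

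Use the box coordinates $y$ with $y_1=\tau$. The \emph{cylinder} of width $W\in\bZ_{>0}$ is the set of sites with $|y_i|\leq W$ for $i\neq1$. Its \emph{layers} are the boxes $L_i$ cut out by $\tau\in\{2i,2i+1\}$. We put $X_{W,N}=\bigcup_{|i|\leq N}L_i$. By \eqref{eqSub}, the covariance of $F$ converges along any exhaustion of the cylinder by boxes, and the limit does not depend on the exhaustion. We denote this limit by $\la\cdot\ra_W$. It is invariant under all the $R_l$.

\begin{lemma}\label{lemRP}
If $f$ is supported on finitely many plaquettes of the cylinder, all contained in $\{\tau\geq l\}$, then $\la\overline{F(R_l^*f)}\,F(f)\ra_W\geq0$.
\end{lemma}

\begin{proof}
It suffices to consider a finite piece of the cylinder that is symmetric under $R_l$. No edge crosses the mirror $\tau=l$. For $\bn=\be_1$ no plaquette crosses it either.

In the diagonal case the mirror bisects some plaquettes. Cut each of them into two triangles, and assign a new real variable to the new edge. Let $F_+$ and $F_-$ be the fluxes through the triangles. Replace the weight $\exp(-F_c^2/2q^2)$ by $\exp(-(F_+^2+F_-^2)/q^2)$. Integration over the new variable restores the old weight up to a constant, and the enlarged model is still gauge invariant.

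In both cases the mirror now carries a connected graph. Extend a spanning tree of this graph to a reflection invariant spanning tree of the whole complex. In that gauge, and conditionally on the variables in the mirror, the two halves are independent and are exchanged by $R_l$. The conditional expectation of $\overline{F(R_l^*f)}F(f)$ is thus a squared modulus.
\end{proof}

Because its cross-section is finite, the cylinder has a unique ground state and a gap. The next lemma is the form in which we need this.

\begin{lemma}\label{lemMix}
For fixed $g$ and $W$, the covariance $\la F_cF_{c'}\ra_{X_{W,N}}$ decays exponentially in $|x_c-x_{c'}|$, uniformly in $N$ and in the positions of $c$ and $c'$.
\end{lemma}

\begin{proof}
Choose a spanning tree of $L_0$ and one edge from $L_0$ to $L_1$, and translate them periodically. In the resulting gauge the action is a sum of terms $S_0$, one for each layer, and terms $S_1$, one for each pair of consecutive layers. Let $T$ be the operator whose kernel is $\exp(-\frac12S_0-S_1-\frac12S_0')$, integrated over the edges between the two layers.

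Both $L_0$ and $L_0\cup L_1$ are boxes spanned by the tree. Hence $S_0$ and $\frac12S_0+S_1+\frac12S_0'$ are bounded below by a positive multiple of $\|A\|^2+\sum|\phi_x|^4$, up to an additive constant. It follows that $T$ is a Hilbert--Schmidt operator with strictly positive kernel, and that the boundary vector $b=\exp(-S_0/2)$ is in $L^2$. Inserting a factor $F_c$ into the kernel gives another Hilbert--Schmidt operator.

By Jentzsch's theorem \cite[Thm.~V.6.6]{Sch}, the spectral radius of such an operator $T$ is a simple positive eigenvalue with strictly positive left and right eigenfunctions, and all other eigenvalues have smaller modulus. After normalization, $T^k=\Pi+O(\gamma^k)$ with $\gamma<1$ and $\Pi$ of rank one. For plaquettes that are far apart, the covariance has the form
\[
(b,T^iMT^kM'T^jb)\big/(b,T^{2N}b),
\]
where $M$ and $M'$ carry the insertions. The denominator is bounded away from zero. Under $(A,\phi)\mapsto(-A,\bar\phi)$, the operator $M$ is odd, while $T$, $b$ and the eigenfunctions are even. Thus replacing $T^k$ by $\Pi$ gives zero, and the covariance is $O(\gamma^k)$.
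\end{proof}

\begin{proposition}\label{prpLine}
Let $\bn$ be admissible, let $p\perp\bn$, and let $v\in\bn\wedge\Lambda^1$ be a unit vector. There is a function $c:(0,1]\to[0,\infty)$ such that:
\begin{enumerate}
\item $|\Gamma_g(p+\omega\bn)[v]-c(\omega^2)|\leq Cq^2|\omega|$ for $0<|\omega|\leq1$, with $C$ universal;
\item $c\geq\Gamma_g(p)[v]$;
\item for every $s_0\geq0$, the function $z\mapsto(z+s_0)^2c(z)/z$ is convex.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ equal $1$ on $(-1,1)$, $\frac12$ at $\pm1$, and $0$ elsewhere. On the plaquettes of the cylinder define $f_j=\chi(\tau(x_c)-2j)\,f_{p,v}$, for $j\in\bZ$. These cochains are translates of each other, their sum is $f_{p,v}$, and $R_l^*f_j=-f_{l-j}$. Put
\[
r(j)=|L_0|^{-1}\la\overline{F(f_0)}F(f_j)\ra_W,\qquad \hat r_W(\varphi)=\sum_jr(j)e^{ij\varphi}.
\]
By reflection invariance $r$ is even, hence real. It is summable by Lemma \ref{lemMix}, and $|r(j)|\leq Cq^2$ by \eqref{eqBare}.

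By Lemma \ref{lemMix} and the convergence of the covariances away from the ends,
\[
\hat r_W(\varphi)=\lim_{N\to\infty}|X_{W,N}|^{-1}Q_{X_{W,N}}\Big(\sum_je^{ij\varphi}f_j\Big)\qquad\text{for every }\varphi .
\]
In particular $0\leq\hat r_W\leq Cq^2$. For $\varphi=\ell\omega$, the cochain on the right differs from $f_{p+\omega\bn,v}$ by $O(|\omega|)$ on each plaquette. Proposition \ref{prpGamma} and \eqref{eqBare} therefore give
\begin{equation}\label{eqCyl}
\limsup_{W\to\infty}\big|\hat r_W(\ell\omega)-\Gamma_g(p+\omega\bn)[v]\big|\leq Cq^2|\omega|\qquad(|\omega|\leq1).
\end{equation}

Apply Lemma \ref{lemRP} with $l=0$ to combinations of the $f_j$ with $j\geq1$, and with $l=1$ to those with $j\geq2$. We find that the Hankel matrices $(-r(i+j+2))_{i,j\geq0}$ and $(-r(i+j+3))_{i,j\geq0}$ are positive semidefinite. By Stieltjes' theorem, $-r(j+2)=\int\zeta^j\,d\sigma(\zeta)$ for a positive measure $\sigma$ on $[0,\infty)$. Since $r$ is summable, $\sigma$ is carried by $[0,1)$ and $\int(1-\zeta)^{-1}d\sigma<\infty$. Its mass is at most $Cq^2$. With $w=1-\cos\varphi$ we obtain
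\[
\hat r_W(\varphi)=\hat r_W(0)-2r(1)w+2\int\sum_{j\geq2}\zeta^{j-2}(1-\cos j\varphi)\,d\sigma(\zeta).
\]
The second term is $O(q^2\varphi^2)$, and so is the part $\zeta\leq\frac12$ of the integral. For $\zeta>\frac12$ we add the term $j=1$, at a cost of the same order, and use
\[
\sum_{j\geq1}\zeta^j(1-\cos j\varphi)=\frac{1+\zeta}{2(1-\zeta)}\cdot\frac{w}{w+s},\qquad s=\frac{(1-\zeta)^2}{2\zeta}.
\]
Replacing $w$ by $\varphi^2/2$ changes $w/(w+s)$ by a factor $1+O(\varphi^2)$, uniformly in $s$. Since $\hat r_W$ is bounded, we conclude that
\[
\hat r_W(\ell\omega)=c_W(\omega^2)+O(q^2\omega^2),\qquad c_W(z)=\int_{[0,\infty)}\frac z{z+s}\,d\rho_W(s),
\]
for $0<|\omega|\leq1$, uniformly in $W$. Here $\rho_W$ is a finite positive measure with $\rho_W(\{0\})=\hat r_W(0)$.

Set $c=\limsup_Wc_W$. Property 1 follows from \eqref{eqCyl}. Property 2 follows from $c_W\geq\hat r_W(0)$ and from \eqref{eqCyl} at $\omega=0$. Finally,
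\[
\frac{(z+s_0)^2}{z+s}=z+2s_0-s+\frac{(s-s_0)^2}{z+s}
\]
is convex in $z>0$. Integrals and upper limits of convex functions are convex, which proves property 3.
\end{proof}

\subsection{Matching the two sectors}

We now show that the bound \eqref{eqCeiling} is attained. Equality holds on the first coordinate axis, and convexity spreads it along every admissible line.

\begin{theorem}\label{thmMatch}
Suppose that $g_\eps\to g$ and $q_R(g_\eps)\to q_R(g)$. Then, for every $\xi\neq0$,
\begin{equation}\label{eqMatch}
\Gamma_{g_\eps}(\eps\xi)\longrightarrow q_R(g)^2P(\xi).
\end{equation}
\end{theorem}

\begin{proof}
Write $\kappa=q_R(g)^2$ and $\Gamma_\eps=\Gamma_{g_\eps}$. Call $\xi\neq0$ \emph{good} if \eqref{eqMatch} holds.

We begin with a reduction. Suppose that $\xi\cdot\bn\neq0$, and that $\Gamma_\eps(\eps\xi)[v]\to\kappa|P(\xi)v|^2$ for all $v$ in a set spanning $\bn\wedge\Lambda^1$. We claim that $\xi$ is good. By \eqref{eqCeiling}, any limit point $D$ of $\kappa P(\xi)-\Gamma_\eps(\eps\xi)$ satisfies $0\leq D\leq\kappa P(\xi)$. Its kernel therefore contains $\bn\wedge\Lambda^1$ and $\ker P(\xi)$. These two subspaces span $\Lambda^2$. Indeed, a form $w$ orthogonal to both has $\iota_\bn w=0$ and $\xi\wedge w=0$, whence $(\xi\cdot\bn)w=\iota_\bn(\xi\wedge w)=0$. Thus $D=0$.

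Next, every $t\be_1$ with $t\neq0$ is good. For a unit vector $v\in\be_1\wedge\Lambda^1$, Proposition \ref{prpLine} with $p=0$ gives
\[
\Gamma_\eps(\eps t\be_1)[v]\geq q_R(g_\eps)^2-O(\eps).
\]
Since $P(t\be_1)v=v$, the claim follows from \eqref{eqCeiling} and the reduction.

Now let $\bn$ be admissible and $p\perp\bn$, and suppose that $p+\omega_0\bn$ is good for some $\omega_0\neq0$. We show that $p+\omega\bn$ is good for all $\omega\neq0$. Consider $v=\bn\wedge u$, where $u\perp\bn$ is a real unit vector that is either parallel or orthogonal to $p$. Such forms span $\bn\wedge\Lambda^1$. By \eqref{eqP},
\[
|P(p+\omega\bn)v|^2=\frac{\omega^2}{\omega^2+s_0},
\]
with $s_0=0$ in the parallel case and $s_0=|p|^2$ in the orthogonal case. Let $c_\eps$ be the function of Proposition \ref{prpLine} for $g_\eps$, $\eps p$ and $v$. For an arbitrary sequence $\eps_k\to0$ define
\[
\gamma(z)=\limsup_kc_{\eps_k}(\eps_k^2z)=\limsup_k\Gamma_{\eps_k}\big(\eps_k(p\pm\sqrt z\,\bn)\big)[v],\qquad z>0 .
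\]
The function
\[
z\longmapsto\frac{(z+s_0)^2}{z}\,\gamma(z)-\kappa(z+s_0)
\]
is convex on $(0,\infty)$, by property 3 applied with $\eps_k^2s_0$. It is non-positive by \eqref{eqCeiling}, and it vanishes at $z=\omega_0^2$. Hence it vanishes identically. Since the sequence was arbitrary, $\Gamma_\eps(\eps(p+\omega\bn))[v]\to\kappa\omega^2/(\omega^2+s_0)$. The reduction shows that $p+\omega\bn$ is good.

Finally, let $\xi_1\neq0$. Start from $t\be_1$ with $t>2(|\xi_2|+|\xi_3|+|\xi_4|)$, and subtract $\xi_j(\be_1-\be_j)$ for $j=2,3,4$ in turn. At each step the component along $\be_1-\be_j$ is positive before and after the move, so all these points are good. One more move along $\be_1$ reaches $\xi$. Permuting the coordinates covers every $\xi\neq0$.
\end{proof}

\section{Continuum limits and states}\label{secLim}

Theorem \ref{thmMatch} concerns only the two-point function. It nevertheless determines the whole state, because the Laplace transform lies between the Gaussian defined by the dynamical sector and the one defined by the topological sector. Throughout this section $F_\eps$ is distributed according to $\la\cdot\ra_{g_\eps}$.

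\subsection{The state on the dynamical sector}

\begin{proposition}\label{prpUpper}
If $g_\eps\to g$ in any manner, then for every $f\in\Omega^2_c$
\[
\limsup_{\eps\to0}\log\mL_{g_\eps}(f_\eps)\leq\tfrac12q_R(g)^2\|Pf\|^2 .
\]
\end{proposition}

\begin{proof}
Let $h\in\Omega^3_c$ and $k=f-\delta h$. Since $dF=0$, we may replace $f_\eps$ by $f_\eps-\delta h^\eps$. Tile $\bZ^4$ by cubes $B$ of $L^4$ sites. Write $f_\eps-\delta h^\eps=f'+f''$, where $f'$ is the restriction of $k_\eps$ to the plaquettes inside the cubes. By \eqref{eqDisc}, $\limsup\|f''\|^2\leq C\|k\|^2/L$. For conjugate exponents $s,s'>1$, H\"older's inequality and Proposition \ref{prpBracket} give
\[
\log\mL_{g_\eps}(f_\eps)\leq\frac1s\sum_B\log\mL_B(sk_\eps)+\frac{s'q_\eps^2}2\|f''\|^2 .
\]

For a cochain $w$ on $B$ with $\|w\|\leq1$, expanding $\cosh F(w)$ and using \eqref{eqBare} yields
\[
\log\mL_B(w)\leq\tfrac12Q_B(w)+\exp(q_\eps^2/2)\,\|w\|^4 .
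\]
For fixed $L$ there are $O(\eps^{-4})$ contributing cubes, and $\|k_\eps\|^4=O(\eps^8)$ on each of them. The quartic terms are therefore negligible. The quadratic terms form a Riemann sum, so
\[
\limsup_{\eps\to0}\log\mL_{g_\eps}(f_\eps)\leq\frac s2\int\Gamma_{g,L}(0)[k(x)]\,dx+\frac{Cs'q^2\|k\|^2}L .
\]
Let $L\to\infty$ and then $s\to1$. The bound becomes $\frac12q_R(g)^2\|f-\delta h\|^2$, and its infimum over $h$ is the claimed one.
\end{proof}

\begin{proposition}\label{prpLimit}
If $g_\eps\to g$ and $q_R(g_\eps)\to q_R(g)$, then for every $f\in\Omega^2_c$
\[
\log\mL_{g_\eps}(f_\eps)\longrightarrow\tfrac12q_R(g)^2\|Pf\|^2 .
\]
\end{proposition}

\begin{proof}
The rescaled lattice Fourier transform $\eps^2\widehat{f_\eps}(\eps\xi)$ is a Riemann sum, and it converges to the continuum transform $\hat f(\xi)$. Rescale $\xi$ in \eqref{eqParseval}, and use Theorem \ref{thmMatch} and Fatou's lemma. This gives
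\[
\liminf_{\eps\to0}Q_{g_\eps}(f_\eps)\geq q_R(g)^2\int_{\bR^4}|P(\xi)\hat f(\xi)|^2\frac{d\xi}{(2\pi)^4}=q_R(g)^2\|Pf\|^2 .
\]
Now combine $\log\mL\geq\frac12Q$ with Proposition \ref{prpUpper}.
\end{proof}

\subsection{Factorization of the limit state}

By a \emph{Higgs density} we mean a family of random variables
\[
H_\eps=\sum_xh_\eps(x)\big(|\phi_x|^2-\la|\phi_x|^2\ra_{g_\eps}\big),
\]
where $h_\eps\geq0$ is finitely supported and $\sup h_\eps\to0$. The main example is $h_\eps(x)=Z_\eps h(\eps x)$, with a test function $h\geq0$ and any normalization $Z_\eps\to0$. We can now prove the main result.

\begin{theorem}\label{thmMain}
Let $g_\eps=(q_\eps,\mu_\eps,\lambda_\eps)$ converge to $g=(q,\mu,\lambda)\in(0,\infty)\times\bR\times(0,\infty)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $g$ is approached from the symmetric side, that is, $q_\eps\geq q$, $\mu_\eps\geq\mu$ and $\lambda_\eps\geq\lambda$;
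\item[(b)] $q_R(g)=0$;
\item[(c)] more generally, $\liminf q_R(g_\eps)\geq q_R(g)$.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}
\item $F_\eps$ converges to the free Maxwell field of charge $q_R(g)$, in law in $H^{-s}_{\rm loc}(\bR^4)$ for every $s>2$. All moments and Laplace transforms of the smeared fields converge as well.
\item The charge does not run in the limit: $\Gamma_{g_\eps}(\eps\xi)\to q_R(g)^2P(\xi)$ for every $\xi\neq0$.
\item Let $H^1_\eps,\dots,H^N_\eps$ be Higgs densities with $\sup_\eps\la\exp(tH^i_\eps)\ra_{g_\eps}<\infty$ for all real $t$. In every joint subsequential limit, the Maxwell field is independent of $(H^1,\dots,H^N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $q_R$ is monotone and non-negative, each of (a) and (b) implies (c). Since $q_R$ is upper semicontinuous, (c) implies $q_R(g_\eps)\to q_R(g)$. Statement 2 is then Theorem \ref{thmMatch}.

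Proposition \ref{prpLimit} gives the convergence of Laplace transforms, hence that of moments and of finite-dimensional distributions. For a smooth cutoff $\chi$, the bound \eqref{eqBare} shows that the Fourier transform of $\chi F_\eps$ has bounded second moment, uniformly in $\eps$ and in the frequency. So $\chi F_\eps$ is bounded in mean square in every $H^{-s}$ with $s>2$. This gives tightness and proves statement 1.

For statement 3, let $H_\eps$ be a Higgs density and consider
\[
\mathcal R_\eps=\frac{\la\exp(F_\eps(f)-H_\eps)\ra_{g_\eps}}{\la\exp(-H_\eps)\ra_{g_\eps}} .
\]
In a finite box this ratio is the Laplace transform of the model with masses $\mu_x=\mu_\eps+h_\eps(x)$. Put $g'_\eps=(q_\eps,\mu_\eps+\sup h_\eps,\lambda_\eps)$. Lemma \ref{lemGin} and the infinite volume limit give
\[
\mL_{g_\eps}(f_\eps)\leq\mathcal R_\eps\leq\mL_{g'_\eps}(f_\eps).
\]
Since $g'_\eps\to g$, Propositions \ref{prpUpper} and \ref{prpLimit} show that $\log\mathcal R_\eps\to\frac12q_R(g)^2\|Pf\|^2$. Apply this to $H_\eps=\sum_it_iH^i_\eps$ with $t_i\geq0$. The joint Laplace transform of the limit then factorizes for $t\in[0,\infty)^N$. It is entire in $t$, so it factorizes everywhere.
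\end{proof}

\begin{remark}[Zero charge]
The vacuum polarization $\Pi(\xi)$ is defined on the dynamical sector by $\Gamma(\xi)^{-1}=q^{-2}+\Pi(\xi)$. If $q_R(g)>0$, statement 2 says that $\Pi(\eps\xi)$ tends to the scalar $q_R(g)^{-2}-q^{-2}$, whatever $\xi$ is. The subtracted vacuum polarization therefore tends to zero. A non-zero limit for it is possible only if $q_R(g)=0$. This is the alternative predicted in \cite{LP}.
\end{remark}

\begin{remark}[Scope]\label{remScope}
For fixed $q$ and $\lambda$, case (a) includes every approach to the critical mass from the symmetric phase, as well as the critical theory itself. Since $q_R$ is monotone, case (c) also includes approaches from both sides, except at countably many values of $\mu$.

All three couplings may also vary along a critical surface. Let $\mu=\mu_c(q,\lambda)$ be any continuous surface. The restriction of $q_R$ to it is upper semicontinuous, so by Baire's theorem it is continuous on a dense $G_\delta$ subset. At each point of this subset, monotonicity gives (c) for every approach with $\mu_\eps\geq\mu_c(q_\eps,\lambda_\eps)$.

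Three questions remain open. If $q_R$ jumps at $g$ and the approach is from its lower side, we have only the Gaussian bound of Proposition \ref{prpUpper}. If $q_R(g)=0$, we do not identify the limit of $F_\eps$ divided by a vanishing factor. Finally, we say nothing about the self-interaction of the neutral matter that decouples from the photon.
\end{remark}

\subsection{An example: large bare charge}

Theorem \ref{thmMain} assumes that the bare charge has a limit in $(0,\infty)$. If $q_\eps\to0$, then $F_\eps\to0$ by \eqref{eqBare}. The opposite extreme can be treated through Abelian duality, which trades the magnetic field for a gas of integer electric currents. The same argument shows that $q_R$ is not identically zero.

\begin{proposition}
There are constants $q_0$ and $C$ such that
\[
q_R(g)^2\geq q^2-Cq^4\exp(-q^2/32)
\]
for all $q\geq q_0$ and all $\mu,\lambda$. If $q_\eps\to\infty$, then $F_\eps/q_\eps$ converges to the free Maxwell field of unit charge, for arbitrary $\mu_\eps$ and $\lambda_\eps$.
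\end{proposition}

\begin{proof}
Fix $a\in\Omega^1_c$, $\eps\leq1$, and a cube $X$ that contains the support of $a^\eps$ well inside. Integrating over $\phi$ gives a positive gauge invariant function
\[
Z(A)=\sum_Jw(J)e^{i(J,A)},
\]
where $J$ runs over the lattice $\mathcal J$ of integer $1$-cochains on $X$ with $\delta J=0$. The coefficients $w(J)$ are non-negative, as one sees by expanding the hopping terms. They form a positive definite function on $\mathcal J$, because $Z>0$. Shifting $A$ by $q^2a^\eps$ in the Gaussian integral gives
\[
\mL_X(da^\eps)=\exp\big(\tfrac12q^2\|da^\eps\|^2\big)\,\mathbb E\cos\big(q^2(J,a^\eps)\big).
\]
Here $\mathbb E$ refers to the weight $w(J)\exp(-q^2\mathcal E(J)/2)$, with the Coulomb energy
\[
\mathcal E(J)=\sup_A\big(2(J,A)-\|dA\|^2\big)\geq\|J\|^2/16 .
\]
In particular $Q_X(da^\eps)=q^2\|da^\eps\|^2-q^4\,\mathbb E(J,a^\eps)^2$.

Let $\mathbb E'$ refer to the Gaussian weight $\exp(-q^2\|J\|^2/32)$ on $\mathcal J$. The density of $\mathbb E$ with respect to $\mathbb E'$ is even and positive definite, so it is a positive mixture of functions $\cos(J,t)$. For a centred Gaussian measure on any Euclidean lattice, any two functions $\cos(J,t)$ and $\cos(J,t')$ have non-negative covariance \cite[Cor.~2.2]{RS}. Hence $\mathbb E\cos(J,t')\geq\mathbb E'\cos(J,t')$ for all $t'$, and so
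\[
\mathbb E(J,a^\eps)^2\leq\mathbb E'(J,a^\eps)^2 .
\]

Decompose $J$ according to the connected components of its support. Each component $\gamma$ is divergence free, and under $\mathbb E'$ the signs of the components can be flipped independently. Deleting $\gamma$ shows that it occurs as a component with probability at most $\exp(-q^2n/32)$, where $n=\|\gamma\|^2$. It annihilates constant $1$-forms, and both its diameter and its $\ell^1$ norm are at most $n$. Thus $|(\gamma,a^\eps)|\leq C_a\eps^2n^2$. At most $C_a\eps^{-4}C^n$ such $\gamma$ meet the support of $a^\eps$. For $q\geq q_0$ we obtain
\[
\mathbb E'(J,a^\eps)^2\leq C_a\sum_{n\geq1}C^nn^4\exp(-q^2n/32)\leq C_a'\exp(-q^2/32).
\]
Letting $X$ grow, we find, uniformly in $\eps$, $\mu$ and $\lambda$,
\begin{equation}\label{eqStrong}
Q_g(da^\eps)\geq q^2\|da^\eps\|^2-C_a'q^4\exp(-q^2/32).
\end{equation}
Fix one $a$ with $da\neq0$. Then \eqref{eqStrong}, \eqref{eqDisc}, \eqref{eqBare} and Proposition \ref{prpUpper} give the first claim.

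Now let $q_\eps\to\infty$ and $f\in\Omega^2_c$. Applying \eqref{eqBare} to $f_\eps-\delta h^\eps$ and optimizing over $h$ gives
\[
\limsup_{\eps\to0}\log\mL_{g_\eps}(f_\eps/q_\eps)\leq\tfrac12\|Pf\|^2 .
\]
Approximating $f$ in $L^2$ by forms $da+\delta h$, and using \eqref{eqStrong} and \eqref{eqBare}, gives $\liminf Q_{g_\eps}(f_\eps/q_\eps)\geq\|Pf\|^2$. Since $\log\mL\geq\frac12Q$, the Laplace transforms converge. Tightness follows as in Theorem \ref{thmMain}.
\end{proof}

\begin{thebibliography}{DKLM26}\small
\bibitem[Aiz82]{Aiz} M.~Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models}, Commun. Math. Phys. 86 (1982) 1.
\bibitem[ADC21]{ADC} M.~Aizenman and H.~Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models}, Ann. of Math. 194 (2021) 163.
\bibitem[AKM19]{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.
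\bibitem[B+93]{Baig} M.~Baig, H.~Fort, J.~B.~Kogut, S.~Kim and D.~K.~Sinclair, \emph{Logarithmic triviality of scalar quantum electrodynamics}, Phys. Rev. D 48 (1993) R2385.
\bibitem[BCD16]{BCD} M.~Benini, M.~Capoferri and C.~Dappiaggi, \emph{Hadamard states for quantum Abelian duality}, arXiv:1611.10282.
\bibitem[BN87]{BN} C.~Borgs and F.~Nill, \emph{The phase diagram of the Abelian lattice Higgs model. A review of rigorous results}, J. Stat. Phys. 47 (1987) 877.
\bibitem[BFS79]{BFS} D.~Brydges, J.~Fr\"ohlich and E.~Seiler, \emph{On the construction of quantized gauge fields. I}, Ann. Phys. 121 (1979) 227.
\bibitem[Cha24]{Cha} S.~Chatterjee, \emph{A scaling limit of $SU(2)$ lattice Yang--Mills--Higgs theory}, arXiv:2401.10507.
\bibitem[Dri87]{Dri} B.~K.~Driver, \emph{Convergence of the $U(1)_4$ lattice gauge theory to its continuum limit}, Commun. Math. Phys. 110 (1987) 479.
\bibitem[DKLM26]{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers and I.~Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\leq\Delta\leq-\frac12$}, arXiv:2603.06268.
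\bibitem[FJ60]{FJ} P.~G.~Federbush and K.~A.~Johnson, \emph{Uniqueness property of the twofold vacuum expectation}, Phys. Rev. 120 (1960) 1926.
\bibitem[Fr\"o82]{Fro} J.~Fr\"ohlich, \emph{On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions}, Nucl. Phys. B 200 (1982) 281.
\bibitem[FILS78]{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity. I}, Commun. Math. Phys. 62 (1978) 1.
\bibitem[GML54]{GML} M.~Gell-Mann and F.~E.~Low, \emph{Quantum electrodynamics at small distances}, Phys. Rev. 95 (1954) 1300.
\bibitem[Gin70]{Gin} J.~Ginibre, \emph{General formulation of Griffiths' inequalities}, Commun. Math. Phys. 16 (1970) 310.
\bibitem[Gro83]{Gro} L.~Gross, \emph{Convergence of $U(1)_3$ lattice gauge theory to its continuum limit}, Commun. Math. Phys. 92 (1983) 137.
\bibitem[KK86]{KK} T.~Kennedy and C.~King, \emph{Spontaneous symmetry breakdown in the Abelian Higgs model}, Commun. Math. Phys. 104 (1986) 327.
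\bibitem[LP55]{LP} L.~D.~Landau and I.~Ya.~Pomeranchuk, \emph{On point interactions in quantum electrodynamics}, Dokl. Akad. Nauk SSSR 102 (1955) 489.
\bibitem[L\"us90]{Lus} M.~L\"uscher, \emph{Charge screening and an upper bound on the renormalized charge in lattice QED}, Nucl. Phys. B 341 (1990) 341.
\bibitem[OAI26]{OAI} OpenAI, \emph{The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data}, preprint (2026), github.com/openai/math.
\bibitem[RSD15]{RS} O.~Regev and N.~Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, arXiv:1502.04796.
\bibitem[Sch74]{Sch} H.~H.~Schaefer, \emph{Banach lattices and positive operators}, Springer, 1974.
\end{thebibliography}

\end{document}
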